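# Non-uniqueness of energy-conserving solutions of the defocusing supercritical wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p>5$ we construct compactly supported data of arbitrarily small energy for which the real scalar equation $u_{tt}-\Delta u+|u|^{p-1}u=0$ on $\mathbb R^3$ has a continuum of global finite-energy solutions. These solutions are strongly continuous in the energy space, are bounded at each positive time, and conserve energy locally and globally. Thus the weak solutions of Segal, Lions and Strauss are not unique anywhere in the three-dimensional supercritical range. The proof uses intermittent high-frequency waves to prescribe the linearization of the equation.

## 1. Introduction

Consider real solutions of
$$
\Box u+f(u)=0,\qquad \Box=\partial_t^2-\Delta,\qquad f(u)=|u|^{p-1}u, \tag{1.1}
$$
on $[0,\infty)\times\mathbb R^d$, with data $(u_0,u_1)$ in the energy space $\mathcal E=(H^1\cap L^{p+1})\times L^2$. A *weak solution* is a distributional solution of this Cauchy problem with $(u,u_t)\in L^\infty_{\rm loc}([0,\infty);\mathcal E)$. The energy density is
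$$
e(u)=\tfrac12u_t^2+\tfrac12|\nabla u|^2+\tfrac1{p+1}|u|^{p+1}.
$$
Global weak solutions satisfying the energy inequality exist for every $p>1$, by work of Segal [18], Lions [15] and Strauss [20]. Their uniqueness for supercritical powers, which means $p>5$ when $d=3$, has remained open.

### Previous results

- For $d=3$ and $p<5$, weak solutions are unique (Ginibre–Velo [9]).
- For $d=3$ and $p=5$, weak solutions satisfying the local energy identity are unique (Masmoudi–Planchon [16]).
- In the supercritical case, a classical solution is unique among weak solutions satisfying the energy inequality (Struwe [21]).
- Supercritical instability, norm inflation and loss of regularity were proved by Lebeau [14], Christ–Colliander–Tao [6] and Ibrahim–Majdoub–Masmoudi [11]. Blow-up is known for certain defocusing systems (Tao [22]) and for the real scalar equation with certain powers in dimensions $d\ge4$ (Cadiot–Ionescu–Palasek [4], Shao–Wei–Zhang [19]). These results do not produce two solutions with the same data.
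- Following Christ [5] and Ashkarian–Bhargava–Gismondi–Novack [2], non-uniqueness has recently been proved for gKdV [10], cubic NLS [24], and a one-dimensional wave equation with quadratic derivative nonlinearity (Qu–Zhang [17]). Those solutions have infinite energy, and their nonlinear terms are defined in a generalized sense.

To our knowledge, no example of non-uniqueness for (1.1) in the energy class was known, for any $d$ or $p$.

### New results

Put
$$
\alpha=\frac2{p-1},\qquad s_c=\frac32-\alpha .
$$
The condition $p>5$ is equivalent to $\alpha<\frac12$, and to $s_c>1$.

**Theorem 1.** *Let $d=3$ and let $p>5$ be real. There are data $(u_0,u_1)$, supported in a ball $\{|x|\le R_0\}$ and smooth away from $x=0$, that admit a continuum of global weak solutions of (1.1). Any two of these solutions differ in every neighbourhood of $(t,x)=(0,0)$. Each has the following properties.*

1. *$(u,u_t)\in C([0,\infty);H^s\times H^{s-1})$ for every $s<s_c$. In particular, $(u,u_t)\in C([0,\infty);\mathcal E)$.*
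2. *The energy is constant on $[0,\infty)$, and $\partial_te(u)=\operatorname{div}(u_t\nabla u)$ in distributions.*
3. *The function $u$ is continuous away from $(0,0)$, vanishes for $|x|>t+R_0$, and satisfies $|u(t,x)|\le C(t+|x|)^{-\alpha}$.*

*For any fixed $s<s_c$, both $R_0$ and $\|(u_0,u_1)\|_{H^s\times H^{s-1}}$ can be made arbitrarily small. So can the energy.*

**Corollary 2.** *Let $d\ge3$ and $p>5$. The data that admit a continuum of global weak solutions satisfying the energy inequality are dense in $\mathcal E$.*

By [9, 16], the range of $p$ in Theorem 1 is sharp: **on $\mathbb R^3$, weak solutions satisfying the local energy identity are unique for all data if and only if $p\le5$.**

The theorem is also sharp in space-time integrability. The Strichartz estimate $\|w\|_{L^4_{t,x}}\lesssim\|\Box w\|_{L^{4/3}_{t,x}}$, applied to a difference of solutions, gives uniqueness among weak solutions in $L^{2(p-1)}_{t,x}$. By property 3, our solutions lie in weak $L^{2(p-1)}_{t,x}$.

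Since the supports can be taken small, the examples also give non-uniqueness on a short time interval on $\mathbb T^3$ and in any domain of $\mathbb R^3$. We do not treat the supercritical powers $p\le5$ in dimensions $d\ge4$.

### Method

We take the following mechanism from [2], which builds on the intermittent constructions of Buckmaster–Vicol [3]. The self-interactions of intermittent oscillations generate a prescribed low-frequency field, while their cross-interactions are negligible. The remaining oscillatory errors need only be small in a weak topology. The oscillations may be large in the critical norm, because concentration makes them summable in every supercritical norm.

In [2] this mechanism cancels a stress. Here it prescribes the *linearized potential*. We construct discretely self-similar waves $Z_k$ such that
$$
\Box Z_k+f(Z_k)\rightharpoonup0,\qquad f'(Z_k)\rightharpoonup V,
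$$
where $\Box+V$ has a nonzero solution with zero Cauchy data. We correct $Z_k$ to an exact solution, and show that the instability survives.

Deducing non-uniqueness from an unstable self-similar solution is the strategy of Jia–Šverák [12], Vishik [23] and Albritton–Brué–Colombo [1]. Lacunary critical data also appear in Coiculescu–Palasek [7]. Our instability is parametric resonance inside a barrier, as in Colombini–Petkov–Rauch [8]. The additional constraint here is that both the barrier and the periodic pumping must be built from waves travelling along light rays. The weighted supremum norms are in the spirit of John [13].

## 2. Linear theory

Until the proof of Corollary 2, $d=3$. Write
$$
X=(t,x),\quad r=|x|,\quad \rho=t+r,\quad \Omega=([0,\infty)\times\mathbb R^3)\setminus\{(0,0)\}.
$$
Let $\mathcal X_\beta$ be the space of continuous functions on $\Omega$ with $\|v\|_\beta=\sup\rho^{-\beta}|v|<\infty$. The symbol $\rightharpoonup$ denotes convergence in distributions on $\{t>0\}$. For bounded sequences in $\mathcal X_\beta$, this is weak-$*$ convergence in $L^\infty$ on compact subsets of $\Omega$.

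### 2.1. The Duhamel operator

The solution of $\Box v=F$ with zero data is
$$
EF(t,x)=\frac1{4\pi}\int_{|x'-x|<t}\frac{F(t-|x'-x|,x')}{|x'-x|}\,dx'.
$$
The operator $E$ is positive. It is also *causal*: $EF$ on $\{\rho\le R\}$ depends only on $F$ on that set. We use the classical fact that $E^2F(X)$ is $1/(8\pi)$ times the integral of $F$ over the solid backward light cone of $X$.

For radial $F$,
$$
EF(t,r)=\frac1{2r}\iint r'F(t',r')\,dt'\,dr', \tag{2.1}
$$
where the region of integration is
$$
t',r'\ge0,\qquad |t-r|\le t'+r'\le t+r,\qquad t'-r'\le t-r .
$$
Consequently, for $\beta>-1$,
$$
E\rho^{\beta-2}\le\frac1{4r}\int_{|t-r|}^{t+r}\sigma^\beta\,d\sigma\le\frac12\max\Big(1,\frac1{1+\beta}\Big)\rho^\beta. \tag{2.2}
$$
For $0<\epsilon<\beta+1$, it follows that
$$
E(1_{\rho\le\delta}\,\rho^{\beta-2})\le C\delta^\epsilon\rho^{\beta-\epsilon}. \tag{2.3}
$$

Causality and (2.3) give a *truncation principle*. When studying $EF$ on a compact subset of $\Omega$, we may multiply $F$ by a cutoff in $C_c(\Omega)$. The resulting error is arbitrarily small, uniformly over bounded sets of $F\in\mathcal X_{\beta-2}$. In particular, $EF$ is continuous, and $E:\mathcal X_{\beta-2}\to\mathcal X_\beta$ is bounded.

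**Lemma 3.** *Let $\beta>-1$.*

*(a) If $F_k$ is bounded in $\mathcal X_{\beta-2}$, then $EF_k$ is precompact in $L^1_{\rm loc}(\Omega)$. If also $F_k\rightharpoonup0$, then $EF_k\to0$ in $L^1_{\rm loc}(\Omega)$.*

*(b) If $v_k$ is bounded in $\mathcal X_\beta$ and tends to zero in measure on $\{\rho\le R\}$, then $E(\rho^{-2}E(\rho^{-2}|v_k|))\to0$ uniformly on compact subsets of $\{0<\rho\le R\}$.*

*Proof.* (a) After truncation, $F_k$ is bounded in $L^2$. The energy estimate bounds $EF_k$ locally in space-time $H^1$. Apply Rellich's theorem.

(b) Split the inner source at $\rho=\delta$ and the outer source at $\rho=\delta_1$. By (2.2) and (2.3), the expression is at most
$$
\delta_1^{-2}\delta^{-2}E^2|v_k|+C\delta_1^{-2}\delta^\epsilon\rho^{\beta+2-\epsilon}+C\delta_1^\epsilon\rho^{\beta-\epsilon}.
$$
On $\{\rho\le R\}$ we have $E^2|v_k|\le\frac1{8\pi}\int_{\rho\le R}|v_k|$, which tends to zero by dominated convergence. Let $k\to\infty$, then $\delta\to0$, then $\delta_1\to0$. ∎

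### 2.2. Discretely self-similar potentials

Fix $L>1$. For $\lambda\in\mathbb C$, let
$$
\mathcal Y_\lambda=\{v\in C(\Omega):v(LX)=L^\lambda v(X)\}=\rho^\lambda\mathcal Y_0 .
$$
This is a closed subspace of $\mathcal X_{\operatorname{Re}\lambda}$. Convergence in it is uniform convergence on the compact shell $\{1\le\rho\le L\}$.

For real $V\in\mathcal Y_{-2}$ and $\operatorname{Re}\lambda>-1$, define an operator on $\mathcal Y_0$ by
$$
K_V(\lambda)v=\rho^{-\lambda}E(V\rho^\lambda v).
$$
By (2.2), it is holomorphic in $\lambda$, with norm at most $C\|V\|_{-2}$ locally uniformly in $\lambda$. Let $\Sigma(V)$ be the set of $\lambda$ for which $I+K_V(\lambda)$ is not invertible. We call $V$ **unstable** if $\Sigma(V)$ meets $\{\operatorname{Re}\lambda>0\}$.

Write $v_k\rightsquigarrow0$ if $v_k$ is bounded in $\mathcal Y_0$ and tends to zero in $L^1_{\rm loc}(\Omega)$. For fixed $\lambda$, and bounded sequences $V_k\in\mathcal Y_{-2}$ and $v_k\in\mathcal Y_0$, Lemma 3 gives:

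- **(P1)** The sequence $K_{V_k}v_k$ is precompact in $L^1_{\rm loc}$. If $V_kv_k\rightharpoonup0$, in particular if $v_k\rightsquigarrow0$, then $K_{V_k}v_k\rightsquigarrow0$.
- **(P2)** If $v_k\rightsquigarrow0$, then $\|K_{V_k}^2v_k\|_0\to0$.

**Lemma 4.** *The Fredholm alternative holds for $I+K_V(\lambda)$. Thus $\lambda\in\Sigma(V)$ if and only if $h+E(Vh)=0$ for some nonzero $h\in\mathcal Y_\lambda$. The set $\Sigma(V)$ is discrete in $\{\operatorname{Re}\lambda>-1\}$, and $\sup\operatorname{Re}\Sigma(V)<\infty$.*

*Proof.* By (P1), and (P2) applied to differences, $K_V(\lambda)^3$ is compact. The Fredholm alternative follows from the Riesz theory of operators with a compact power.

With $\gamma=\operatorname{Re}\lambda$, homogeneity gives
$$
\|K_V(\lambda)^2\|\le\|V\|_{-2}^2\sup_{\rho=1}E(\rho^{-2}E\rho^{\gamma-2}).
$$
The right side tends to zero as $\gamma\to\infty$, by causality and Lemma 3(b) applied to $\min(\rho,1)^\gamma$. Hence $I+K_V^3$ is invertible for large $\operatorname{Re}\lambda$. By the analytic Fredholm theorem it is invertible outside a discrete set. Finally, $I+K_V^3=(I+K_V)(I-K_V+K_V^2)$. ∎

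The next lemma says that instability survives merely weak perturbations.

**Lemma 5.** *Suppose that $V_k$ is bounded in $\mathcal Y_{-2}$ and $V_k\rightharpoonup V\in\mathcal Y_{-2}$.*

*(a) On any compact subset of $\{\operatorname{Re}\lambda>-1\}\setminus\Sigma(V)$, the operators $I+K_{V_k}(\lambda)$ have uniformly bounded inverses for large $k$.*

*(b) If $V$ is unstable, then so is $V_k$ for all large $k$.*

*Proof.* Write $K_k=K_{V_k}$ and $K=K_V$.

(a) Suppose not. By the Fredholm alternative, along a subsequence there are $\lambda_k\to\lambda\notin\Sigma(V)$ and $\|v_k\|_0=1$ with $(I+K_k(\lambda_k))v_k\to0$. By Cauchy's estimates we may replace $\lambda_k$ by $\lambda$.

By (P1), a further subsequence of $v_k$ converges in $L^1_{\rm loc}$. Therefore $(V-V_k)v_k\rightharpoonup0$, and
$$
(I+K)v_k=(I+K_k)v_k+K_{V-V_k}v_k\rightsquigarrow0 .
$$
By (P2), $(I+K)K^2v_k\to0$ in norm, so $K^2v_k\to0$ in norm. Hence
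$$
v_k=K^2v_k+(I-K)(I+K)v_k\rightsquigarrow0 .
$$
Using (P2) again, $v_k=K_k^2v_k+(I-K_k)(I+K_k)v_k\to0$ in norm. This is a contradiction.

(b) Take $\lambda_0\in\Sigma(V)$ and a closed disc in $\{\operatorname{Re}\lambda>0\}$, centred at $\lambda_0$, containing no other point of $\Sigma(V)$. Suppose that $\Sigma(V_k)$ misses this disc along a subsequence. By (a) on the boundary and the maximum principle, the operators $(I+K_k(\lambda_0))^{-1}$ are uniformly bounded.

Work at $\lambda_0$, and take $h\ne0$ with $(I+K)h=0$. By (P1),
$$
g_k:=(I+K_k)h=K_{V_k-V}h\rightsquigarrow0 .
$$
Put $h_k=h-(I-K_k)g_k$. Then $h_k\to h$ in $L^1_{\rm loc}$. But $(I+K_k)h_k=K_k^2g_k\to0$ in norm, so $h_k\to0$. This is a contradiction. ∎

**Lemma 6.** *If $\beta>\max(-1,\sup\operatorname{Re}\Sigma(V))$, then $v\mapsto v+E(Vv)$ has a bounded right inverse $\mathcal G$ on $\mathcal X_\beta$ that preserves real functions.*

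*Proof.* First let $g$ be continuous and supported in $\{L^{-1}\le\rho\le L\}$. Put
$$
g_\lambda(X)=\sum_{n\in\mathbb Z}L^{-n\lambda}g(L^nX)\in\mathcal Y_\lambda .
$$
For $\operatorname{Re}\lambda$ near $\beta$, let $v_\lambda\in\mathcal Y_\lambda$ solve $v_\lambda+E(Vv_\lambda)=g_\lambda$. For each $X$, the value $v_\lambda(X)$ is holomorphic in $\lambda$ and has period $2\pi i/\log L$.

Let $\mathcal G_0g$ be the average of $v_\lambda$ over one vertical period. The corresponding average of $g_\lambda$ is $g$, so $\mathcal G_0g+E(V\mathcal G_0g)=g$. By Cauchy's theorem, we may take the average on either line $\operatorname{Re}\lambda=\beta\pm\epsilon$, for a small $\epsilon>0$. Thus
$$
|\mathcal G_0g|\le C\|g\|_{L^\infty}\min(\rho^{\beta-\epsilon},\rho^{\beta+\epsilon}).
$$

Now choose a continuous $\chi$ supported in the same shell with $\sum_n\chi(L^{-n}X)=1$. For $g\in\mathcal X_\beta$, set
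$$
\mathcal Gg(X)=\sum_{n\in\mathbb Z}\mathcal G_0[\chi\,g(L^n\cdot)](L^{-n}X).
$$
The $n$th term is bounded by $C\|g\|_\beta\,\rho^\beta\min_\pm(L^{-n}\rho)^{\pm\epsilon}$, so $\mathcal G$ is bounded. It is a right inverse because $v\mapsto E(Vv)$ commutes with dilation by $L$. For real $g$, take the real part. ∎

## 3. An unstable potential built from light rays

A **beam** with centre $y\in\mathbb R^3\setminus\{0\}$ is a function
$$
a(t,x)=\frac1{|x-y|}\,b\Big(\phi(t,x),\frac{x-y}{|x-y|}\Big),\qquad \phi=|x-y|-t,
$$
where $b\in C_c^\infty((0,|y|)\times S^2)$ is real. We call $\phi$ its phase. Rotations, dilations and real multiples of beams are beams.

A beam is smooth for $t\ge0$. On its support, $\rho\ge|y|-\phi\ge c>0$ and $|x-y|\simeq\rho\simeq1+t$. Polar coordinates about $y$ give $\Box a=-|x-y|^{-3}\Delta_{S^2}b$. The same computation gives, for every smooth function $\Theta$ and every $k$,
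$$
\Box\big(a\,\Theta(k\phi)\big)=(\Box a)\,\Theta(k\phi). \tag{3.1}
$$
Moreover, $|a|+\rho^2|\Box a|\le C\rho^{-1}1_{\rho\ge c}$.

Given $L>1$ and finitely many beams $a_j$, with centres $y_j$ and phases $\phi_j$, define for $\nu=(j,n)$ and $n\in\mathbb Z$
$$
a_\nu(X)=L^{n\alpha}a_j(L^nX),\qquad \phi_\nu(X)=\phi_j(L^nX),\qquad y_\nu=L^{-n}y_j .
$$
We call $(a_\nu)$ a **beam system** if all the centres $y_\nu$ are distinct. For some $c_0>0$,
$$
|a_\nu|+\rho^2|\Box a_\nu|\le C\rho^{-\alpha}(L^n\rho)^{\alpha-1}1_{L^n\rho>c_0}. \tag{3.2}
$$
The sum of these bounds converges locally uniformly on $\Omega$ and is at most $C\rho^{-\alpha}$. The sum over $n\ge0$ is at most $C\min(\rho^{-\alpha},\rho^{-1})$.

**Proposition 7.** *There are $L>1$ and a beam system for which $p\sum_\nu|a_\nu|^{p-1}\in\mathcal Y_{-2}$ is unstable.*

The proof occupies the rest of this section. Its auxiliary parameters are not used afterwards.

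### Step 1. Continuous superpositions

Fix $y=(0,0,2)$. For a beam $a$ centred at $y$ and a continuous function $m\ge0$ of period $\log L$, put
$$
V[a,m](t,x)=\int_{\mathbb R}\int_{SO(3)}m(\sigma)e^{-2\sigma}|a|^{p-1}(e^{-\sigma}t,e^{-\sigma}Ox)\,dO\,d\sigma ,
$$
where $dO$ is Haar probability measure. This is a radial element of $\mathcal Y_{-2}$. Indeed, it is the integral over $[0,\log L]\times SO(3)$ of
$$
m(\sigma)\sum_nL^{2n}e^{-2\sigma}|a|^{p-1}(L^ne^{-\sigma}t,L^ne^{-\sigma}Ox),
$$
which, by (3.2), depends continuously on $(\sigma,O)$ with values in $\mathcal Y_{-2}$.

Take Riemann sums with pairwise distinct nodes $\sigma_j\in(0,\log L)$. Each such sum is $p\sum_\nu|a_\nu|^{p-1}$ for a beam system, since the centres have distinct lengths $2e^{\sigma_j}L^{-n}$. The same applies to a finite sum of potentials $V[a,m]$. By Lemma 5(b), it therefore suffices to find an unstable potential of the form
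$$
V=M\,V[a_{\rm wall},1]+V[a_{\rm pump},m],\qquad M>0. \tag{3.3}
$$

Fix an irrational $\mu\in(0,1)$, and put
$$
\omega=\sqrt{1+\mu},\qquad T=\frac\pi\omega,\qquad c_*=\frac1\pi\int_0^\pi\sin^2\xi\,\frac{\sin2\omega\xi}{2\omega\xi}\,d\xi .
$$
We take $\mu$ so small that $c_*>0$. This is possible because at $\omega=1$ the last expression equals
$$
\frac1{2\pi}\int_0^{\pi/2}\sin^2\xi\,\sin2\xi\,\Big(\frac1\xi-\frac1{\pi-\xi}\Big)d\xi>0 .
$$

We will choose $\epsilon>0$ small, then $\eta\in(0,1)$ small, and then $M$ large. Set $L=e^{\eta T}$. Inside the cone $r<t$, use the coordinates
$$
t=e^{\eta\tau}\cosh\eta\xi,\qquad r=e^{\eta\tau}\sinh\eta\xi .
$$
For radial $V\in\mathcal Y_{-2}$, write $\widetilde V(\tau,\xi)=\eta^2e^{2\eta\tau}V(t,r)$. This function is $T$-periodic in $\tau$, and
$$
|\widetilde V|\le\eta^2\|V\|_{-2}\,e^{-2\eta\xi}. \tag{3.4}
$$

### Step 2. The wall

A pair $(\sigma,\theta)\in(0,2)\times S^2$ labels the light ray $x=y+(\sigma+t)\theta$, on which $\phi=\sigma$. Let $\kappa(\sigma,\theta)$ be the infimum of $|x|/t$ along this ray. It is the distance from $0$ to the half-line $\theta+[0,\infty)(y+\sigma\theta)$, so it is continuous. It equals $0$ at $\theta=-y/2$ and $1$ at $\theta=y/2$. Along the ray, $|x|/t$ takes every value greater than $\kappa(\sigma,\theta)$.

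Choose a smooth $b\ge0$ whose positivity set is exactly the open set
$$
\{(\sigma,\theta):\tfrac12<\sigma<\tfrac32,\ \kappa(\sigma,\theta)>\tanh\pi\eta\},
$$
and let $a_{\rm wall}$ be the corresponding beam. On $\{a_{\rm wall}\neq0,\ t>0\}$, the ratio $|x|/t$ takes exactly the values in $(\tanh\pi\eta,\infty)$.

The potential $V[a_{\rm wall},1]$ is homogeneous of degree $-2$. Its transform is therefore a bounded continuous function $Q(\xi)$, and
$$
Q=0\ \text{ on }[0,\pi],\qquad Q>0\ \text{ on }(\pi,\infty). \tag{3.5}
$$

### Step 3. The pump

Fix an even, nonnegative $g\in C_c^\infty(-\frac12,\frac12)$ such that $G=g^{p-1}$ has integral $1$. Since $\omega<\pi/2$, the number $\widehat G=\int G(\sigma)\cos(2\omega\sigma)\,d\sigma$ is positive. For $\epsilon\le\mu\widehat G$, set
$$
a_{\rm pump}=\frac{2\eta^{-3/(p-1)}}{|x-y|}\,g\Big(\frac{|x-y|-t-1}\eta\Big),\qquad m(\sigma)=\mu+\frac\epsilon{\widehat G}\cos\frac{2\omega\sigma}\eta .
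$$
The function $m$ is nonnegative and has period $\log L$. Let $P_\eta$ be the transform of $V[a_{\rm pump},m]$. We claim that, as $\eta\to0$,
$$
P_\eta(\tau,\xi)\to\mu+\epsilon\cos(2\omega\tau)\frac{\sin2\omega\xi}{2\omega\xi}\quad\text{uniformly on }\mathbb R\times[0,\pi]. \tag{3.6}
$$

Substituting $\sigma=\eta(\tau-\tau')$ gives
$$
P_\eta=\int_{\mathbb R}\int_{S^2}m(\eta(\tau-\tau'))\,e^{2\eta\tau'}\Big(\frac2{|x'-y|}\Big)^{p-1}G\Big(\frac{|x'-y|-t'-1}\eta\Big)\frac{d\theta}{4\pi}\,d\tau',
$$
where $t'=e^{\eta\tau'}\cosh\eta\xi$ and $x'=e^{\eta\tau'}\sinh(\eta\xi)\,\theta$.

For $\xi\le\pi$ we have $|x'|\le\pi\eta t'$. On the support of the integrand this forces $t'=1+O(\eta)$, so $\tau'$ is bounded. For bounded $\tau'$,
$$
\eta^{-1}(|x'-y|-t'-1)=-\tau'-\xi\theta_3+O(\eta).
$$
Thus $P_\eta$ converges uniformly to
$$
\mu+\epsilon\int_{S^2}\cos\big(2\omega(\tau+\xi\theta_3)\big)\frac{d\theta}{4\pi}.
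$$
Evaluating the spherical average proves (3.6).

### Step 4. Parametric resonance in a perfect cavity

Work in $\mathscr H=L^2((\mathbb R/T\mathbb Z)\times(0,\infty))$. Let $W$ be multiplication by
$$
1_{(0,\pi)}(\xi)\cos(2\omega\tau)\frac{\sin2\omega\xi}{2\omega\xi}.
$$
For $\operatorname{Re}z>0$, let $\mathcal R_\infty(z)$ restrict a function to $0<\xi<\pi$, apply the Dirichlet inverse of $(\partial_\tau+z)^2-\partial_\xi^2+\mu$, and extend the result by zero. This operator is diagonal on the functions
$$
e^{2in\omega\tau}\sin(j\xi)\,1_{(0,\pi)},\qquad n\in\mathbb Z,\ j\ge1 .
$$
Let $\Pi_+$ and $\Pi_-$ be the orthogonal projections onto the modes $(n,j)=(0,1)$ and $(-1,1)$ respectively.

Put $\zeta_0=c_*/(2\omega)$ and $\mathbb D=\{|\zeta-\zeta_0|\le\zeta_0/2\}$. For $\zeta\in\mathbb D$, the diagonal entries of $\epsilon\mathcal R_\infty(i\omega+\epsilon\zeta)$ are
$$
\frac\epsilon{(\epsilon\zeta+i(l\omega-\omega_j))(\epsilon\zeta+i(l\omega+\omega_j))},\qquad l=2n+1,\quad\omega_j=\sqrt{j^2+\mu}.
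$$
Both factors in the denominator have modulus at least $\epsilon\zeta_0/2$. For small $\epsilon$, one of them has modulus at least $(|l|+j)/2$. So the entries are bounded by $C/(|l|+j)$.

The resonance condition $l^2\omega^2=\omega_j^2$ reads $(l^2-1)\mu=j^2-l^2$. As $\mu$ is irrational, it holds only for $l=\pm1$, $j=1$. These two entries tend to $\pm1/(2i\omega\zeta)$ as $\epsilon\to0$, and every other entry tends to zero. Therefore
$$
I+\epsilon\mathcal R_\infty(i\omega+\epsilon\zeta)W\longrightarrow A(\zeta):=I+\frac{(\Pi_+-\Pi_-)W}{2i\omega\zeta} \tag{3.7}
$$
in operator norm, uniformly on $\mathbb D$.

On the two normalized resonant modes, the matrix of $W$ has diagonal entries $0$ and off-diagonal entries $c_*$. Hence $A(\zeta)$ is invertible exactly when
$$
\det\begin{pmatrix}1&c_*/(2i\omega\zeta)\\-c_*/(2i\omega\zeta)&1\end{pmatrix}=1-\frac{\zeta_0^2}{\zeta^2}\ne0 .
$$
Thus $A$ is invertible on $\partial\mathbb D$, but not at $\zeta_0$.

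### Step 5. A wall of finite height

On $L^2(0,\infty)$, let $H_M=-\partial_\xi^2+\mu1_{(0,\pi)}+MQ$, with a Dirichlet condition at $0$. On $\mathscr H$, put
$$
\mathcal R_M(z)=((\partial_\tau+z)^2+H_M)^{-1},\qquad B=P_\eta-\mu1_{(0,\pi)} .
$$
We claim that $\mathcal R_M(z)B$ is compact and that, for fixed $\epsilon$ and $\eta$,
$$
\|\mathcal R_M(z)B-\mathcal R_\infty(z)B\|\to0\quad\text{as }M\to\infty, \tag{3.8}
$$
locally uniformly in $\operatorname{Re}z>0$.

For $z'=z+2in\omega$ and $\sigma\ge0$, factorization gives
$$
|z'^2+\sigma^2|\ge(\operatorname{Re}z)(|z'|^2+\sigma^2)^{1/2}.
$$
By the spectral theorem, $w=\mathcal R_M(z)^*F$ therefore satisfies
$$
\|w\|_{H^1}^2+M\iint Q|w|^2\le C\|F\|_{\mathscr H}^2, \tag{3.9}
$$
uniformly in $M$ and locally uniformly in $z$. Here $H^1$ involves both variables. By (3.4) and Rellich's theorem, multiplication by $B$ is compact from $H^1$ to $\mathscr H$. This proves compactness.

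Now let $M_k\to\infty$, let $z_k\to z$, and let $F_k\to F$ weakly in $\mathscr H$. By (3.5) and (3.9), any weak $H^1$ limit of $\mathcal R_{M_k}(z_k)^*F_k$ vanishes at $\xi=0$ and for $\xi\ge\pi$. It solves the adjoint equation in $0<\xi<\pi$, so it equals $\mathcal R_\infty(z)^*F$. The sequence $\mathcal R_\infty(z_k)^*F_k$ has the same weak $H^1$ limit. Hence
$$
B\big(\mathcal R_{M_k}(z_k)^*-\mathcal R_\infty(z_k)^*\big)F_k\to0\quad\text{in }\mathscr H.
$$
Every bounded sequence in $\mathscr H$ has a weakly convergent subsequence, so (3.8) follows.

Let $N=\max_{\partial\mathbb D}\|A^{-1}\|$. Choose $\epsilon$ using (3.7), then $\eta<\epsilon\zeta_0/2$ using (3.6), and then $M$ using (3.8), so that
$$
A_1(\zeta):=I+\mathcal R_M(i\omega+\epsilon\zeta)B\quad\text{satisfies}\quad\sup_{\mathbb D}\|A_1-A\|<\frac1{2N}.
$$
Here we used that $\mathcal R_\infty B$ depends only on the values of $B$ for $\xi<\pi$.

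If $A_1$ were invertible throughout $\mathbb D$, the maximum principle would give $\|A_1(\zeta_0)^{-1}\|\le2N$. Then $A(\zeta_0)$ would be invertible, which is false. By compactness, some $A_1(\zeta)$ has a nontrivial kernel.

We have found $z$ with $\operatorname{Re}z>\eta$ and a nonzero $T$-periodic $\psi\in H^1$, vanishing at $\xi=0$, such that
$$
\big((\partial_\tau+z)^2-\partial_\xi^2+\widetilde V\big)\psi=0,\qquad\widetilde V=MQ+P_\eta .
$$

### Step 6. Return to Minkowski space

Invert the free operator using d'Alembert's formula on the half-line:
$$
\psi(\tau,\xi)=-\frac12\int_0^\infty e^{-z\sigma}\int_{|\xi-\sigma|}^{\xi+\sigma}(\widetilde V\psi)(\tau-\sigma,\xi')\,d\xi'\,d\sigma. \tag{3.10}
$$
By (3.4), $\widetilde V\psi$ is integrable on the cylinder. Thus (3.10) shows that $\psi$ is bounded and continuous. The inner interval has length $2\min(\xi,\sigma)$. A second use of (3.10) therefore shows that $\psi/\xi$ is bounded and extends continuously to $\xi=0$.

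Define $h=e^{z\tau}\psi/r$ for $r<t$, and $h=0$ for $r\ge t$. Put $\lambda=z/\eta-1$, so that $\operatorname{Re}\lambda>0$. Inside the cone,
$$
|h|\le C(t^2-r^2)^{\operatorname{Re}\lambda/2}.
$$
So $h$ is continuous on $\Omega$, and periodicity of $\psi$ gives $h\in\mathcal Y_\lambda$.

Finally, $t\pm r=e^{\eta(\tau\pm\xi)}$ and $dt\,dr=\eta^2e^{2\eta\tau}d\tau\,d\xi$. By (2.1), equation (3.10) is exactly $h=-E(Vh)$ inside the cone. Outside the cone both sides vanish. Hence the potential (3.3) is unstable, and Proposition 7 is proved. ∎

## 4. Realizing the potential by intermittent waves

Fix $L$ and the beam system from Proposition 7. Let $\vartheta=(\vartheta_\nu)$ range over the product of one circle $\mathbb R/2\pi\mathbb Z$ for each $\nu$. Write $\langle\cdot\rangle$ for the mean over this compact group. For a smooth odd $2\pi$-periodic function $\Theta$, put
$$
\mathcal Z(X,\vartheta)=\sum_\nu a_\nu(X)\Theta(\vartheta_\nu),\qquad V_\Theta=\langle f'(\mathcal Z)\rangle=p\langle|\mathcal Z|^{p-1}\rangle\in\mathcal Y_{-2}.
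$$

**Lemma 8.** *One can choose $\Theta$ so that $V_\Theta$ is unstable and $-\alpha\notin\Sigma(V_\Theta)$.*

*Proof.* Let $q=p-1$. Choose a smooth odd $\Theta_\delta$, supported on a fraction at most $\delta$ of the circle, such that $|\Theta_\delta|^q$ has mean $1$.

Consider a finite set $S$ of indices. For $\nu\in S$, replace $\Theta_\delta(\vartheta_\nu)$ by zero wherever $\Theta_\delta(\vartheta_{\nu'})\neq0$ for another $\nu'\in S$. By independence, this changes it by at most $(|S|\delta)^{1/q}$ in $L^q(d\vartheta)$. The modified functions have disjoint supports. Consequently,
$$
\Big\|\sum_{\nu\in S}a_\nu\Theta_\delta(\vartheta_\nu)\Big\|_{L^q(d\vartheta)}\longrightarrow\Big(\sum_{\nu\in S}|a_\nu|^q\Big)^{1/q}
$$
as $\delta\to0$, uniformly on $\{1\le\rho\le L\}$.

The remaining terms have $L^q$ norm at most $\sum_{\nu\notin S}|a_\nu|$, independently of $\delta$. By (3.2), it follows that $V_{\Theta_\delta}\to p\sum_\nu|a_\nu|^q$ in $\mathcal Y_{-2}$. By Lemma 5(b), we can fix $\delta$ so that $V_{\Theta_\delta}$ is unstable.

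The operator $K_{V_{\Theta_\delta}}(-\alpha)$ has a compact cube, so its spectrum is countable. Hence there are real numbers $c$ arbitrarily close to $1$ for which $I+c^qK_{V_{\Theta_\delta}}(-\alpha)$ is invertible. Take $\Theta=c\Theta_\delta$, with $c$ close enough to $1$ to preserve instability. ∎

From now on $\Theta$ is fixed.

**Lemma 9.** *Let $\Phi(X,\vartheta)$ be continuous, with $\langle\Phi(X,\cdot)\rangle=0$ and $|\Phi|\le C\rho^{\beta-2}$ for some $\beta>-1$. Put $\Phi_k(X)=\Phi(X,(k\phi_\nu(X))_\nu)$. Then, as $k\to\infty$, $E\Phi_k\to0$ locally uniformly on $\Omega$, and $\Phi_k\rightharpoonup0$.*

*Proof.* The second assertion follows from the first by applying $\Box$. By truncation and the Stone–Weierstrass theorem, it suffices to treat
$$
\Phi_k=c(X)\exp\Big(ik\sum_\nu m_\nu(|x-y_\nu|-t)\Big),
$$
where $c\in C_c(\Omega)$, the sum is finite, and the real numbers $m_\nu$ are not all zero. Then
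$$
|E\Phi_k(X)|=\Big|\int g_X(x')e^{ik\Psi_x(x')}dx'\Big|,
$$
where
$$
g_X(x')=\frac{c(t-|x'-x|,x')}{4\pi|x'-x|}1_{|x'-x|<t},\qquad\Psi_x(x')=\sum_\nu m_\nu\big(|x'-y_\nu|+|x'-x|\big).
$$

The phase $\Psi_x$ is never constant. If $m_\nu\ne0$ for some $y_\nu\ne x$, it is not differentiable at $y_\nu$, because the centres are distinct. Otherwise it is a nonzero multiple of $|x'-x|$. It is real analytic on the connected complement of a finite set. Hence it is smooth with nonvanishing gradient on an open set of full measure.

Let $X_k\to X$ in $\Omega$. Then $g_{X_k}\to g_X$ in $L^1$. Approximate $g_X$ in $L^1$ by a smooth function compactly supported in that open set. On its support, $\Psi_{x_k}\to\Psi_x$ in $C^2$, so one integration by parts bounds its oscillatory integral by $O(1/k)$. Thus $E\Phi_k(X_k)\to0$. The argument applies along every subsequence, which proves local uniform convergence. ∎

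Define
$$
Z_k=\sum_\nu a_\nu\Theta(k\phi_\nu),\qquad F_k=\sum_\nu(\Box a_\nu)\Theta(k\phi_\nu)+f(Z_k).
$$
By (3.1), $F_k=\Box Z_k+f(Z_k)$. Since $p\alpha=\alpha+2$, estimate (3.2) shows that $Z_k$ is bounded in $\mathcal Y_{-\alpha}$ and $F_k$ is bounded in $\mathcal Y_{-\alpha-2}$.

Both $\Theta$ and $f$ are odd, so $\langle\Theta(\vartheta_\nu)\rangle=\langle f(\mathcal Z)\rangle=0$. Lemma 9 gives
$$
\|EF_k\|_{-\alpha}\to0,\qquad f'(Z_k)\rightharpoonup V_\Theta. \tag{4.1}
$$

Write $N_U(w)=f(U+w)-f(U)-f'(U)w$. If $U,w,w'$ are bounded by a fixed multiple of $\rho^{-\alpha}$, then
$$
|N_U(w)-N_U(w')|\le C\rho^{\alpha-2}(|w|+|w'|)\,|w-w'|. \tag{4.2}
$$

**Proposition 10.** *For large $k$ there are real $v_k\in\mathcal Y_{-\alpha}$, with $\|v_k\|_{-\alpha}\to0$, such that*
$$
v_k=-EF_k-E\big(f(Z_k+v_k)-f(Z_k)\big). \tag{4.3}
$$
*Moreover, with $U_k=Z_k+v_k$, the potential $f'(U_k)$ is unstable for large $k$.*

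*Proof.* Equation (4.3) is
$$
v_k+E(f'(Z_k)v_k)=-EF_k-EN_{Z_k}(v_k).
$$
By Lemma 8, (4.1) and Lemma 5(a), the operator on the left has a uniformly bounded inverse on $\mathcal Y_{-\alpha}$. By (2.2), (4.1) and (4.2), the contraction principle gives a real solution with $\|v_k\|_{-\alpha}\le C\|EF_k\|_{-\alpha}$.

It follows that $f'(U_k)-f'(Z_k)\to0$ in $\mathcal Y_{-2}$. Thus $f'(U_k)\rightharpoonup V_\Theta$, and Lemma 5(b) applies. ∎

## 5. Proof of Theorem 1

Let $D=\{0<\rho\le c_0\}$, with $c_0$ as in (3.2).

### Step 1. Branching at the origin

Fix any $k$ large enough for Proposition 10. Constants in this step may depend on $k$. Put $U=U_k$, $V=f'(U)$ and $\gamma_*=\sup\operatorname{Re}\Sigma(V)\in(0,\infty)$.

Choose $\lambda\in\Sigma(V)$ with $\gamma:=\operatorname{Re}\lambda>\gamma_*/2$. Taking the real or imaginary part of a corresponding mode gives a real $h\in\mathcal X_\gamma$ with
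$$
h+E(Vh)=0,\qquad\limsup_{X\to0}\rho^{-\gamma}|h(X)|>0. \tag{5.1}
$$

Let $\beta=2\gamma+\alpha>\gamma_*$, and let $\mathcal G$ be given by Lemma 6. Choose a continuous cutoff $\chi(\rho)$ that equals $1$ on $D$ and vanishes for $\rho\ge2c_0$. For small $\varepsilon>0$, consider
$$
g\longmapsto-\mathcal GE\big(\chi N_U(\varepsilon h+g)\big)
$$
on the real ball $\|g\|_\beta\le\varepsilon$.

On the support of $\chi$ we have $|\varepsilon h+g|\le C\varepsilon\rho^\gamma$. By (4.2), the image of the map has norm $O(\varepsilon^2)$ in $\mathcal X_\beta$, and its Lipschitz constant is $O(\varepsilon)$. So it has a fixed point $g_\varepsilon$.

By causality, $w_\varepsilon=\varepsilon h+g_\varepsilon$ satisfies
$$
w_\varepsilon=-E\big(f(U+w_\varepsilon)-f(U)\big),\qquad|w_\varepsilon|\le C\varepsilon\rho^\gamma\qquad\text{on }D. \tag{5.2}
$$
Since $\beta>\gamma$, (5.1) shows that $w_\varepsilon$ and $w_{\varepsilon'}$ differ in every neighbourhood of the origin whenever $\varepsilon\ne\varepsilon'$.

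### Step 2. Removing the large scales and continuing globally

Define $Z_k^+$ and $F_k^+$ in the same way as $Z_k$ and $F_k$, using only the indices $\nu=(j,n)$ with $n\ge0$. By (3.2), they agree with $Z_k$ and $F_k$ on $D$. Uniformly in $k$,
$$
|Z_k^+|\le C_1\min(\rho^{-\alpha},\rho^{-1}),\qquad|F_k^+|\le C\min(\rho^{-\alpha-2},\rho^{-3})\le C\rho^{-5/2}.
$$
We have
$$
\|EF_k^+\|_{-\alpha}\to0. \tag{5.3}
$$
Indeed, on $D$ this follows from (4.1), and on compact subsets of $\Omega$ from Lemma 9. For large $\rho$, use the bound $\rho^\alpha|EF_k^+|\le C\rho^{\alpha-1/2}$ from (2.2).

Consider the equation
$$
v=\mathcal Tv:=-EF_k^+-E\big(f(Z_k^++v)-f(Z_k^+)\big). \tag{5.4}
$$

**Claim.** *There is $\delta_2>0$, independent of $k$, with the following property. If $\|EF_k^+\|_{-\alpha}\le\delta_2$, then every real continuous solution $v^\flat$ of (5.4) on $D$ with $|v^\flat|\le\delta_2\rho^{-\alpha}$ extends to a solution in $\mathcal X_{-\alpha}$ on all of $\Omega$.*

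*Proof.* For $|v|,|v'|\le\delta\rho^{-\alpha}$,
$$
|f(Z_k^++v)-f(Z_k^++v')|\le J|v-v'|,\qquad J=p\rho^{-2}\big(C_1\min(1,\rho^{\alpha-1})+\delta\big)^{p-1}.
$$
Fix $\delta$ small and $R>c_0$ large so that $J\le\frac14\rho^{-2}$ for $\rho\ge R$. For $\Lambda>0$, define the weight
$$
\varpi=\rho^{-\alpha}e^{\Lambda\min(t,R+1)}.
$$
The exponential factor is nondecreasing in $t$, and $E\rho^{-\alpha-2}\le\rho^{-\alpha}$ by (2.2). Therefore $E(1_{\rho\ge R}J\varpi)\le\varpi/4$.

Next let $S=1_{c_0\le\rho\le R}\,J\varpi$. The following constants are independent of $\Lambda$.

- For $t\ge R+1$, the bound $S\le Ce^{\Lambda R}\rho^{-\alpha-2}$ gives $ES\le Ce^{-\Lambda}\varpi$.
- For $t\le R+1$, the bound $S\le Ce^{\Lambda t}$ gives $ES\le C\Lambda^{-2}e^{\Lambda t}$. In this time range $ES$ vanishes unless $\rho\le3R+2$, so $ES\le C\Lambda^{-2}\varpi$.

Fixing $\Lambda$ large, we obtain
$$
E(1_{\rho\ge c_0}J\varpi)\le\tfrac12\varpi. \tag{5.5}
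$$

Put $\delta_1=\delta e^{-\Lambda(R+1)}$. Consider the real continuous functions on $\Omega$ that equal $v^\flat$ on $D$ and satisfy $|v|\le\delta_1\varpi$. They form a complete metric space under $\sup|v-v'|/\varpi$. This space is nonempty if $\delta_2\le\delta_1$: extend $\rho^\alpha v^\flat$ to be constant along rays outside $D$.

For such $v$, causality gives $\mathcal Tv=v^\flat$ on $D$. By (2.2) and (5.5),
$$
|\mathcal Tv|\le C\delta_2\rho^{-\alpha}+\tfrac12\delta_1\varpi\le\delta_1\varpi
$$
if $\delta_2$ is small. By (5.5), $\mathcal T$ has Lipschitz constant at most $\frac12$. Its fixed point proves the claim. ∎

Now fix $k$ so large that Proposition 10 applies, $\|v_k\|_{-\alpha}\le\delta_2/2$, and $\|EF_k^+\|_{-\alpha}\le\delta_2$. By (4.3) and (5.2), the function $v^\flat=v_k+w_\varepsilon$ solves (5.4) on $D$. For all sufficiently small $\varepsilon>0$, the claim extends it to a global solution $v^\varepsilon$. Set
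$$
u^\varepsilon=Z_k^++v^\varepsilon\in\mathcal X_{-\alpha}.
$$
Any two of these functions differ in every neighbourhood of the origin.

### Step 3. The common initial data

Let $\ell_\nu$ be the free wave with the same Cauchy data as $a_\nu\Theta(k\phi_\nu)$. By (3.1),
$$
a_\nu\Theta(k\phi_\nu)=\ell_\nu+E\big((\Box a_\nu)\Theta(k\phi_\nu)\big).
$$
For $\nu=(j,n)$, these data are smooth and supported in an annulus $|x|\simeq L^{-n}$. By scaling, their $H^s\times H^{s-1}$ norm is $O(L^{-n(s_c-s)})$ for $n\ge0$ and $s\ge1$.

Their sum over all $\nu$ with $n\ge0$ therefore defines data $(u_0,u_1)\in H^s\times H^{s-1}$ for every $s<s_c$. These data are supported in a ball $\{|x|\le R_0\}$, are smooth away from zero, and satisfy
$$
|\nabla u_0|+|u_1|\le C|x|^{-1-\alpha}. \tag{5.6}
$$
They do not depend on $\varepsilon$. If $u_{\rm lin}$ is the corresponding free wave, equation (5.4) for $u=u^\varepsilon$ becomes
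$$
u=u_{\rm lin}-Ef(u). \tag{5.7}
$$

Since $|f(u)|\le C\rho^{-2-\alpha}$,
$$
\|f(u(t))\|_{L^2}\le Ct^{-1/2-\alpha}. \tag{5.8}
$$
This is integrable at $t=0$ precisely because $p>5$. By (5.7) and the linear energy estimate, $u$ solves (1.1) with data $(u_0,u_1)$, and $(u,u_t)\in C([0,\infty);H^1\times L^2)$.

On the backward cone of a point with $|x|>t+R_0$, the function $u$ is bounded and $u_{\rm lin}=0$. Gronwall's inequality in (5.7) gives $u=0$ there. This proves property 3.

### Step 4. Regularity and energy conservation

The local linear energy estimate, (5.6) and (5.8) give
$$
\|\nabla u(t)\|_{L^2(|x|\le R)}\le CR^{1/2-\alpha}\qquad\text{for }R\ge t .
$$
Summing over the ball $|x|\le t$ and the dyadic annuli outside it, we get
$$
\|\nabla f(u(t))\|_{L^2}\le C\|\rho^{-2}\nabla u(t)\|_{L^2}\le Ct^{-3/2-\alpha}.
$$
Interpolation with (5.8) gives
$$
\|f(u(t))\|_{\dot H^{s-1}}\le Ct^{-1+(s_c-s)}\qquad\text{for }1\le s<s_c .
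$$
This is integrable at zero, so (5.7) yields continuity in $H^s\times H^{s-1}$. Since $p>5$, we have $\frac32-\frac3{p+1}<s_c$. Hence $H^s\subset L^{p+1}$ for $s$ close to $s_c$. Property 1 follows.

The source $f(u)$ lies in $L^1_{\rm loc}L^2$, so the linear local energy identity holds:
$$
\partial_t\big(\tfrac12u_t^2+\tfrac12|\nabla u|^2\big)-\operatorname{div}(u_t\nabla u)=-f(u)u_t .
$$
For $t>0$, the function $u$ is locally bounded and locally in space-time $H^1$. The chain rule gives $f(u)u_t=\partial_t|u|^{p+1}/(p+1)$. This proves the local energy identity, and conservation of energy for $t>0$. Continuity in $\mathcal E$ extends conservation to $t=0$. Property 2 follows.

Finally, the symmetry $u\mapsto\sigma^\alpha u(\sigma t,\sigma x)$ preserves all these properties. As $\sigma\to\infty$, it shrinks the support of the data and makes their $H^s\times H^{s-1}$ norm $O(\sigma^{s-s_c})$ for $1\le s<s_c$. This completes the proof of Theorem 1. ∎

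## 6. Proof of Corollary 2

For $x\in\mathbb R^d$, let $\bar x$ denote its first three coordinates. Fix $\chi\in C_c^\infty(\mathbb R^d)$ equal to $1$ on the unit ball. Consider data
$$
(\varphi_0,\varphi_1)+\chi(x)\,(u_0,u_1)(\bar x), \tag{6.1}
$$
where $(u_0,u_1)$ comes from Theorem 1 and $\varphi_0,\varphi_1\in C_c^\infty$ vanish on the unit ball. The second term can be made arbitrarily small in $\mathcal E$, so translates of such data are dense in $\mathcal E$.

Let $u$ be any of the solutions in Theorem 1. By property 3, there are times $t_N\to0$ such that $|u|\le N$ for $t\ge t_N$. The function $f_N(v)=\min(|v|,N)^{p-1}v$ is globally Lipschitz. Hence $\Box w+f_N(w)=0$ has a global energy-conserving solution $w_N$ with data
$$
(\varphi_0,\varphi_1)+\chi(x)\,(u,u_t)(t_N,\bar x).
$$
These data converge to (6.1) in $\mathcal E$. By uniqueness in cones for the Lipschitz equation,
$$
w_N(t,x)=u(t+t_N,\bar x)\qquad\text{for }t+|x|<1 .
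$$

We pass to the limit as in [20]. The primitives $G_N(v)=\int_0^vf_N$ increase to $|v|^{p+1}/(p+1)$, and $|f_N|^{(p+1)/p}\le(p+1)G_N$. Energy conservation therefore bounds $w_N$ locally in space-time $H^1$, and bounds $f_N(w_N)$ in $L^\infty_tL^{(p+1)/p}_x$.

Along a subsequence, $w_N\to w$ almost everywhere and in $C_{\rm loc}([0,\infty);L^2_{\rm loc})$, and $f_N(w_N)\to f(w)$ in $L^1_{\rm loc}$. Thus $w$ is a global weak solution with data (6.1). Weak lower semicontinuity and Fatou's lemma give the energy inequality.

On $\{t+|x|<1\}$ we have $w(t,x)=u(t,\bar x)$. Different choices of $u$ therefore give different solutions $w$. ∎
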